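\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand\PA{\mathsf{PA}}
\newcommand\vtc{\mathsf{VTC^0}}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\res{\mathbin\restriction}
\newcommand\cat{{}^\frown}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\fl[1]{\lfloor#1\rfloor}
\newcommand\p[1]{\langle#1\rangle}
\DeclareMathOperator\cl{cl}
\DeclareMathOperator\dom{dom}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\title{Models of arithmetic determined by their order types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in ZFC that every model of Peano arithmetic has an elementary extension that is determined up to isomorphism
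by its order type, even among models of the weak theory $\vtc$. In particular, distinct completions of $\PA$ have
incomparable classes of order types of models, which solves Problem~14 of Friedman's 1975 list. We also obtain
real-closed exponential fields with a unique integer part satisfying $\vtc$, up to isomorphism, and we observe that an
uncountable model of $\vtc$ need not be an exponential integer part.
\end{abstract}

\section{Introduction}\label{sec:intro}

All countable nonstandard models of arithmetic have the same order type, and their additive groups carry little more
information. Je\v r\'abek~\cite{jer} showed that these groups are recursively saturated already for models of the
bounded arithmetic $\vtc$. He deduced that the ordered group of integers of a countable model is isomorphic to its
subgroup of logarithmically bounded integers, and he used such an isomorphism to make the model an exponential integer
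part of a real-closed exponential field. He asked what happens for uncountable models \cite[Question~7.1]{jer}.

This method relies on the fact that one reduct can support different arithmetics. For uncountable models, the extent of
this phenomenon has been unclear even for the order reduct. The basic question was posed by Friedman
\cite[Problem~14]{fri}:
\begin{Que}\label{que:friedman}
Do all completions of $\PA$ have the same order types of nonstandard models?
\end{Que}
Partial results are surveyed by Bovykin and Kaye~\cite{bk}. Pabion~\cite{pab} proved that for uncountable~$\kappa$, a
model of $\PA$ is $\kappa$-saturated iff its order is. The closest earlier work we know is by Shelah~\cite{sh:order},
who studied how much of a model its order can determine and, using~$\diamondsuit$, characterized when two elements must
have isomorphic sets of predecessors. We are not aware of a previous answer to Question~\ref{que:friedman}, even under
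additional set-theoretic hypotheses.

We show that the order can determine the whole model.
\begin{Thm}\label{thm:main}
Every model of $\PA$ has an elementary extension $M$ such that for every $N\vDash\vtc$,
\[\p{N,<}\simeq\p{M,<}\implies\p{N,+,\cdot,<}\simeq\p{M,+,\cdot,<}.\]
\end{Thm}
Thus each completion of $\PA$ has a model whose order type is not shared by a model of any other completion. We derive a
uniqueness result for integer parts in Corollary~\ref{cor:ip}. A separate short argument shows that countability cannot
be dropped from Je\v r\'abek's theorem (Proposition~\ref{prop:eip}).

The proof has three steps. First, we mark many initial segments of~$M$ by gaps of different cofinalities, so that any
arithmetic on the order of~$M$ has to respect their cosets. Second, we arrange that every function respecting these
cosets agrees on some square with a function coded in~$M$, up to a small error. Third, we apply this to a Takagi-like
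function of~$N$ whose graph displays the addition and multiplication tables of~$N$ at all scales.

We use several known ideas. The model is based on Gaifman's iterated extensions by definable types~\cite{gai}. The gaps
come from indiscernibles that add no small elements, as in Paris and Mills~\cite{pm}. Excluding undefinable maps by
adding limits along the branches of a tree is the idea of Shelah's black box (see \cite[Chapter~XIII]{em}, and
\cite{sh:iv} for models with only definable automorphisms). The combinatorial input is a variant of Brown's
lemma~\cite{bro} on piecewise syndetic sets.

Section~\ref{sec:prelim} fixes notation. We construct a definable type in Section~\ref{sec:nets} and the model in
Section~\ref{sec:model}. The three steps above occupy Sections \ref{sec:gaps}, \ref{sec:local}, and~\ref{sec:recover}.
Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

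See~\cite{ks} for background on models of~$\PA$. We identify signed integers, tuples, and finite sets with their codes.
\emph{Terms} are parameter-free definable Skolem functions. Distances in the plane are taken in the maximum norm, and a
\emph{square of side~$n$} is a set $p+[0,n]^2$.

We identify a model of $\vtc$ with its ordered semiring of binary numbers. Every model of
$\mathsf{I\Delta_0+\Omega_1}$, and in particular of~$\PA$, is a model of~$\vtc$. We use that $\vtc$ has division with
remainder, powers $b^j$ with logarithmic exponents, and sums of logarithmically many rationals given by a
$\mathrm{TC}^0$ function, with their usual properties~\cite{jer,jer:imul}.

A \emph{scheme} assigns to each formula $\varphi(\vec x,\vec y)$ a formula $d\varphi(\vec y)$, both without parameters.
Let $A\prec B$ be models of~$\PA$. A tuple $\vec u\in B$ \emph{obeys} the scheme over~$A$ if
$\varphi(\vec u,\vec a)\leftrightarrow d\varphi(\vec a)$ for all $\varphi$ and $\vec a\in A$. In that case, let
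$w=f(\vec u,\vec a)$ for a term~$f$. We will use two standard facts.
\begin{itemize}
\item[(D1)] If $w$ is bounded by an element of~$A$, then $w\in A$. Indeed, $\{x\in A:x\le w\}$ is definable and bounded
in~$A$, so it has a maximum.
\item[(D2)] If $w\in A$, then $w=f'(\vec a)$ for a term $f'$ computed from $f$ and the scheme. Indeed, the scheme turns
the equation $f(\vec u,\vec a)=x$ into a definition of~$w$.
\end{itemize}

For an uncountable regular cardinal~$\kappa$, a \emph{$\kappa$-gap} in a linear order is a partition into a lower part
of cofinality~$\kappa$ and an upper part of coinitiality~$\kappa$.
\begin{Lem}\label{lem:gap}
Let $N\vDash\vtc$, and let $K$ be the set of $a\in N$ such that $[0,a]$ has no $\kappa$-gap. Then $K$ is an initial
segment closed under $+$ and~$\cdot$. For $u\le v$, we have $v-u\in K$ iff $[u,v]$ has no $\kappa$-gap.
\end{Lem}
\begin{proof}
Translations are order isomorphisms, which gives the last claim and closure under addition. The interval $[0,uv)$
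consists of copies of $[0,v)$ indexed by $[0,u)$. A $\kappa$-gap in it either splits one of the copies or induces a
$\kappa$-gap in $[0,u)$.
\end{proof}
In particular, both $K$ and the relation $\abs{u-v}\in K$ depend only on the order of~$N$.

We also need the free set theorem~\cite{haj}: if $\kappa>\omega_1$ and $E_j\subseteq\kappa$ is countable for each
$j<\kappa$, there is $X\subseteq\kappa$ of size~$\kappa$ such that $i\notin E_j$ for all distinct $i,j\in X$. To
\emph{thin out} a $\kappa$-sequence is to pass to a subsequence of length~$\kappa$.

\section{Nets and markers}\label{sec:nets}

We begin with a type of dense finite sets whose individual points contain no information about the size of the set. Let
$g(a)$ be the $a$-fold iterate of $x\mapsto2^x$ applied to~$a$.

\begin{Def}
A \emph{net} $z$ consists of a number $\gamma>0$, a square of side $g(\gamma)$, and a subset $S$ of the square such that
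every point of the square is within distance $\gamma$ of~$S$. We write
\[a_1=\gamma,\qquad a_2=g(a_1),\qquad a_3=g(a_2).\]
The net \emph{settles} a function $d$ if either $d$ is constant on~$S$ with value below~$\gamma$, or $d>2a_3$ everywhere
on~$S$.

A finite set of nets is \emph{$r$-large} if for any $r$ functions, some net in the set with $\gamma\ge r$ settles all of
them. A set of nets is \emph{large} if it has an $r$-large finite subset for every~$r$.
\end{Def}
Only finitely many values of the functions matter in this definition, so largeness is arithmetical.

\begin{Lem}\label{lem:large}
$\PA$ proves that the set of all nets is large, and that whenever a large definable set is definably split into finitely
many pieces, one of them is large.
\end{Lem}
\begin{proof}
We may argue in the conservative extension $\mathsf{ACA_0}$. Suppose that no finite set of nets is $r$-large. Whether a
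net settles~$d$ depends on finitely many of the statements $d(y)\le w$. By K\"onig's lemma, there are therefore
$d_1,\dots,d_r\colon\N^2\to\N\cup\{\infty\}$ that are not simultaneously settled by any net with $\gamma\ge r$.

Call a set \emph{sparse} if for every~$m$, all sufficiently large squares contain a square of side~$m$ disjoint from it.
Finite unions of sparse sets are sparse, and $\N^2$ is not sparse. Choose a partial function $\sigma$ from
$\{1,\dots,r\}$ to~$\N$, with a domain of maximal size, such that
\[Y=\{y:d_i(y)=\sigma(i)\text{ for all }i\in\dom\sigma\}\]
is not sparse. For some~$m$, there are arbitrarily large squares in which $Y$ meets every subsquare of side~$m$. Let
$\gamma$ exceed $m$, $r$, and the values of~$\sigma$. By maximality, the set of $y\in Y$ such that $d_i(y)\le2a_3$ for
some $i\notin\dom\sigma$ is a finite union of sparse sets. One of our squares thus contains a square of side $g(\gamma)$
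that avoids it. Its intersection with~$Y$ gives a net settling all the~$d_i$, a contradiction.

For the second claim, suppose that $P=\bigcup_{j<m}P_j$ is large but no $P_j$ is. There is one $r$ such that no $P_j$
has an $r$-large finite subset. Take an $mr$-large finite $F\subseteq P$, and for each~$j$, take $r$ functions
witnessing that $F\cap P_j$ is not $r$-large. These $mr$ functions contradict the choice of~$F$.
\end{proof}

\begin{Lem}\label{lem:type}
There is a recursive scheme that defines over every $A\vDash\PA$ a complete type $q$ of a net which has $\gamma>A$ and
settles all functions definable with parameters from~$A$.
\end{Lem}
\begin{proof}
Given a large definable set $P$ and a formula $\varphi(z,b)$, define by recursion in $\PA$ large sets $P_0=P$ and
$P_{b+1}=\{z\in P_b:\varphi(z,b)\}$ if the latter is large, and $P_{b+1}=\{z\in P_b:\neg\varphi(z,b)\}$ otherwise. Let
$P'$ be the union over all~$b$ of the least $b$-large finite subset of~$P_b$. Then $P'\subseteq P$ is large, and for
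each~$b$, the truth value of $\varphi(z,b)$ is eventually constant on~$P'$.

Start with the set of all nets, and apply this step successively to all formulas. The eventual truth values form a
complete type~$q$ given by a recursive scheme. A large set stays large when a bounded set is removed. Hence for each
term $f$ and each~$b$, it contains arbitrarily large nets that have $\gamma>b$ and settle $f(\cdot,b)$. This property
therefore belongs to~$q$.
\end{proof}

Next we add two sequences of indiscernibles, which will produce the gaps. List all terms as
$f_j(z,b,\vec u,\vec v)$, $j\in\omega$, with all possible divisions of their variables into these four groups. For a
net~$z$ and $e\in\{1,2\}$, put $A^e_0=[0,a_{e+1})$, and continue as follows.
\begin{itemize}
\item $A^2_{j+1}\subseteq A^2_j$ is such that for all $b\le\gamma$ and $\vec u<a_2$, the value $\min\{f_j,a_2+1\}$ is
the same for all increasing tuples $\vec v$ from $A^2_{j+1}$.
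\item $A^1_{j+1}\subseteq A^1_j$ is such that for all $b\le\gamma$, the value $\min\{f_j,a_1+1\}$ is the same for all
increasing tuples $\vec u$ from $A^1_{j+1}$ and $\vec v$ from $A^2_{j+1}$.
\end{itemize}
In each case we take the least such set of maximal size, so that $A^e_j$ is given by a term in~$z$. Assume that $\gamma$
is nonstandard. The colourings used for $A^e_{j+1}$ have standard arity and at most $2^{2^{a_e}}$ colours. By the finite
Ramsey theorem, each step removes only a standard number of exponentials from the tower $a_{e+1}=g(a_e)$. Hence all the
sets $A^e_j$ are infinite.

A \emph{block over~$A$} consists of a realization $z$ of~$q$ in an elementary extension of~$A$, together with two
increasing families of \emph{markers} $m^e_\iota\in\bigcap_jA^e_j$, $e=1,2$, indexed by linear orders. Blocks with any
given index orders exist by compactness.

\begin{Lem}\label{lem:block}
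Consider a block over~$A$, increasing tuples of markers $\vec m^1,\vec m^2$, and any point $y\in S$ in the extension.
\begin{enumerate}
\item[(i)] The tuple $z,\vec m^1,\vec m^2$ obeys over $A$ a recursive scheme computed from the lengths of
$\vec m^1,\vec m^2$. The point $y$ obeys over $A$ a fixed recursive scheme.
\item[(ii)] No element of $[\gamma,2a_3]$ is definable from $y$ and parameters in~$A$.
\item[(iii)] If $f$ is a term, $b\in A$, and $f(z,b,\vec m^1,\vec m^2)\le a_e$, then this value does not change when
$\vec m^e$ is replaced by another increasing tuple of markers from the same family.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (iii) holds by construction, as $b<\gamma$. Likewise, the truth value of a formula
$\varphi(z,b,\vec m^1,\vec m^2)$ can be computed from the first elements of suitable sets $A^1_j,A^2_j$. These are terms
in~$z$, so Lemma~\ref{lem:type} gives the first claim of~(i). Since $z$ settles characteristic functions, $y$ has the
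same type over~$A$ as $\min S$, which gives the second claim. Part (ii) holds because $z$ settles each function
$f(\cdot,b)$.
\end{proof}

\section{Construction of the model}\label{sec:model}

Fix $M_0\vDash\PA$ and a cardinal $\lambda=\beth_\lambda>\abs{M_0}$ of cofinality~$\omega_1$; then
$\lambda^\omega=\lambda$. Call $\kappa<\lambda$ \emph{suitable} if $\kappa=(2^\mu)^+$ for some $\mu\ge\abs{M_0}$. There
are $\lambda$ suitable cardinals. Each of them is regular, exceeds $\omega_1$, and satisfies $\nu^\omega<\kappa$ for all
$\nu<\kappa$.

Let $J=\lambda\times\Z$, ordered lexicographically. A \emph{node} is a nonempty finite sequence from~$J$, and a
\emph{branch} is an element of~$J^\omega$. One node or branch is \emph{left of} another if they differ at some position,
and it has the smaller entry at the first such position. We order nodes by
\[s\prec t\iff\text{$s$ properly extends $t$, or $s$ is left of $t$.}\]
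Choose distinct suitable cardinals $\kappa_{s,e}$ for all nodes~$s$ and $e\in\{1,2\}$. Let
$L_{s,e}=(\kappa_{s,e}+\kappa_{s,e}^*)\times\Z$, ordered lexicographically, where $^*$ reverses the order.

By compactness, there is $B\succ M_0$ generated over $M_0$ by one block for each node, such that block~$s$ is a block
over the submodel $B_{\prec s}$ generated by $M_0$ and the earlier blocks, and its markers are indexed by $L_{s,1}$
and~$L_{s,2}$. Its net is denoted $z_s$, with data $S_s$ and $a_e(s)$. The nets and markers are the \emph{generators}.
Define $B_{\preceq s}$ analogously. Schemes can be composed, so (D1) shows that $B_{\prec s}$ and $B_{\preceq s}$ are
initial segments of~$B$. In particular, all points of $S_s$ lie in $B_{\preceq s}$.

A \emph{transversal} is a tuple obtained by choosing finitely many distinct nodes, and for each of them, say~$s$, either
a tuple of generators from block~$s$ or a single point of~$S_s$. Applying Lemma~\ref{lem:block}(i) to these pieces from
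the top down, we get:
\begin{itemize}
\item[(T)] A transversal obeys over $M_0$ a scheme computed from the kinds of its pieces, listed in the order~$\prec$.
If all its nodes are $\succ t$, it obeys the same scheme over $B_{\preceq t}$.
\end{itemize}

Our model will be a submodel of an ultrapower $B^\omega/\mathcal U$, where $\mathcal U$ is nonprincipal. An
\emph{operation} is a recursive sequence $F=\p{f_n:n\in\omega}$ of terms of the same arity, acting on $B^\omega$
coordinatewise. There are countably many operations, and they are closed under composition and minimization.

A \emph{thread} is a pair $\p{\eta,k}$, where $\eta$ is a branch and $k\ge1$. Its \emph{nodes} are $\eta\res j$ for
$j\ge k$. The only node of a generator is that of its block. Generators and threads are called \emph{letters}. An
\emph{expression} is an operation formally applied to an element of~$M_0$ and finitely many letters. List the
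expressions as $\p{\tau_\xi:\xi<\lambda}$ so that each of them occurs cofinally often. The \emph{height} of a branch is
the supremum of the ordinals occurring in its entries; it is below~$\lambda$.

Let $s$ be a node and $\alpha=\p{\xi,i}\in J$. The \emph{label} of $s\cat\alpha$ is $\tau_\xi$, provided that
\begin{itemize}
\item each letter of $\tau_\xi$ is a generator from block~$s$ or has all its nodes left of $s\cat\alpha$, and
\item the threads of $\tau_\xi$ lie on branches of height below~$\xi$.
\end{itemize}
Otherwise the label is~$0$. We now assign values in $B^\omega$. Generators and elements of $M_0$ denote constant
sequences. Let $y_{s\cat\alpha}(n)$ be the $n$th coordinate of the value of the label of $s\cat\alpha$ if this is a
point of~$S_s$, and $\min S_s$ otherwise. The thread $\p{\eta,k}$ denotes the sequence of points
\[c_{\eta,k}(n)=\sum_{k\le j<n}y_{\eta\res(j+1)}(n).\]
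This is a valid recursion on~$\xi$ because of the condition on heights. For the same reason, we can define the
\emph{rank} of a branch $\eta$ as the least ordinal above the ranks of all branches occurring in labels of nodes
on~$\eta$. By induction, all ranks are countable.

\begin{Def}
$M\subseteq B^\omega/\mathcal U$ is the set of values of all expressions. For $P\subseteq M$, $\cl(P)$ is the closure of
$M_0\cup P$ under operations. The sets $M_{\prec s}$ and $M_{\preceq s}$ consist of the elements of~$M$ represented by
sequences from $B_{\prec s}$ and $B_{\preceq s}$, respectively.
\end{Def}
Since $M$ is closed under terms, $M_0\prec M\prec B^\omega/\mathcal U$. The sets $M_{\prec s}$ and $M_{\preceq s}$ are
initial segments closed under operations, $M_{\prec s}<a_1(s)$, and $M$ is the union of the $M_{\preceq s}$ for $s$ of
length~$1$. An operation with parameters in~$M$, restricted to a bounded set, is coded in~$M$.

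A set of letters is \emph{reduced} if two distinct letters in it share a node only when both are generators. Two reduced
tuples have the same \emph{shape} if
\begin{itemize}
\item corresponding letters are of the same kind, and corresponding threads have the same~$k$;
\item a $\prec$-preserving bijection between their sets of nodes matches the nodes of corresponding letters;
\item markers from the same family occur in the same order in both tuples.
\end{itemize}
A shape is determined by a finite part of the tree, so there are countably many shapes. The next lemma says that the
behaviour of a reduced tuple does not depend on labels.

\begin{Lem}\label{lem:shape}
Let $\vec w$ be a reduced tuple.
\begin{enumerate}
\item[(i)] For operations $F,F'$ and $b\in M_0$, the truth of $F(b,\vec w)<F'(b,\vec w)$ depends only on the shape
of~$\vec w$.
\item[(ii)] If all nodes of $\vec w$ are $\succ t$ and $P\subseteq M_{\preceq t}$, then
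$\cl(\vec w,P)\cap M_{\preceq t}=\cl(P)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The $n$th coordinate of $\vec w$ is obtained by addition from a transversal, whose scheme can be computed from $n$ and
the shape. Apply (T) in each coordinate, and for~(ii), also~(D2).
\end{proof}

\begin{Lem}\label{lem:reduce}
Every finite set $\Sigma$ of letters is included in $\cl(\Sigma')$ for a finite reduced set $\Sigma'$ such that
\begin{enumerate}
\item[(a)] $\Sigma'$ contains all generators of~$\Sigma$, and
\item[(b)] for each branch $\eta$ carrying a thread of~$\Sigma$, there is $k$ such that $\Sigma'$ contains $\p{\eta,k}$
and $z_{\eta\res j}$ for all $1\le j<k$.
\end{enumerate}
Moreover, if $\kappa$ is suitable, any sequence $\p{\Sigma_i:i<\kappa}$ of such sets can be thinned out, and the
$\Sigma'_i$ chosen, so that $\bigcup_i\Sigma'_i$ is reduced.
\end{Lem}
\begin{proof}
It suffices to treat sequences. We first obtain reduced sets $\Sigma'_i$ satisfying (a),~(b), and two more conditions:
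\begin{enumerate}
\item[(c)] Each node of $\Sigma'_i$ is the node of a generator of~$\Sigma_i$, or it lies on or left of a branch
of~$\Sigma_i$.
\item[(d)] The threads of the $\Sigma'_i$ can be numbered so that for each~$l$, the $l$th threads are either all equal,
or have pairwise disjoint sets of nodes.
\end{enumerate}
After thinning, the finite multiset of ranks of the branches of~$\Sigma_i$ is independent of~$i$. We use induction on
this multiset. If it is empty, take $\Sigma'_i=\Sigma_i$.

Otherwise, let $\eta_i$ be the rightmost branch of~$\Sigma_i$. If for each~$k$ there are fewer than $\kappa$ distinct
nodes $\eta_i\res k$, there are fewer than $\kappa$ distinct~$\eta_i$. Thus we can thin out and fix $k$ so that either
all $\eta_i$ are equal, or the $\eta_i\res k$ are distinct. Increasing $k$ and thinning again, we may assume that the
other branches of $\Sigma_i$ are left of $\eta_i\res k$, and that the first node of every letter of~$\Sigma_i$ has
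length below~$k$.

Form $\Sigma^-_i$ from $\Sigma_i$ by deleting the threads on~$\eta_i$, and adding $z_{\eta_i\res j}$ and the letters of
the label of $\eta_i\res(j+1)$ for all $1\le j<k$. Then $\Sigma_i\subseteq\cl(\Sigma^-_i,c_{\eta_i,k})$. The new
branches have smaller rank than~$\eta_i$, so after thinning, the induction hypothesis applies to the sets~$\Sigma^-_i$.
All their branches are left of $\eta_i\res k$, and none of their generators has a node extending $\eta_i\res k$. By~(c),
no node of $(\Sigma^-_i)'$ extends $\eta_i\res k$. Hence $\Sigma'_i=(\Sigma^-_i)'\cup\{\p{\eta_i,k}\}$ is reduced, and
it satisfies (a)--(d).

It remains to make the union reduced. The constant threads in~(d) belong to every $\Sigma'_j$, so they cause no
conflict. Each $\Sigma'_j$ has countably many nodes, hence it meets the nonconstant threads of $\Sigma'_i$ for only
countably many~$i$. Apply the free set theorem.
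\end{proof}

\begin{Cor}\label{cor:support}
Let $s$ be a node.
\begin{enumerate}
\item[(i)] Let $\Sigma$ be a finite reduced set containing $z_t$ for every nonempty initial segment $t$ of~$s$. Then
$\cl(\Sigma)\cap M_{\preceq s}$ is generated by those letters of~$\Sigma$ that are generators from block~$s$ or have all
their nodes $\prec s$.
\item[(ii)] $M_{\preceq s}=\bigcap_{t\succ s}M_{\preceq t}$.
\end{enumerate}
\end{Cor}
\begin{proof}
(i): No thread of $\Sigma$ contains an initial segment of~$s$, so its nodes are all $\prec s$ or all $\succ s$. Use
Lemma~\ref{lem:shape}(ii).

(ii): By Lemma~\ref{lem:reduce}, any $w\in M$ lies in $\cl(\Sigma)$ for some $\Sigma$ as in~(i). Let $s^+$ be the next
sibling of~$s$. If $t=s^+\cat\alpha$ with $\alpha$ small enough, no node of $\Sigma$ lies in the $\prec$-interval
$(s,t]$. By Lemma~\ref{lem:shape}(ii), $w\in M_{\preceq t}$ then implies $w\in M_{\preceq s}$.
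\end{proof}

\section{Initial segments defined by the order}\label{sec:gaps}

Let $K_{s,e}$ be the set of $a\in M$ such that $[0,a]$ has no $\kappa_{s,e}$-gap.

\begin{Thm}\label{thm:gaps}
For every node $s$ and $e\in\{1,2\}$, we have $a_e(s)\in K_{s,e}$ and $a_{e+1}(s)\notin K_{s,e}$.
\end{Thm}
\begin{proof}
Put $\kappa=\kappa_{s,e}$. The markers indexed by $L_{s,e}$ lie below $a_{e+1}(s)$, and the two halves of $L_{s,e}$ form
a $\kappa$-gap. Any $w\in M$ is generated by a finite reduced set containing~$z_s$. Two markers sufficiently close to
the gap, one on each side, extend this set to tuples of the same shape. By Lemma~\ref{lem:shape}(i), $w$ does not
separate them. Thus the two halves determine a $\kappa$-gap of~$M$, and $a_{e+1}(s)\notin K_{s,e}$.

Now let $\p{u_i:i<\kappa}$ be strictly increasing and $\p{v_i:i<\kappa}$ strictly decreasing, with
$u_i<v_j\le a_e(s)$ for all $i,j$. We have to find an element between the two sequences.

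By Lemma~\ref{lem:reduce} and Corollary~\ref{cor:support}(i), after thinning, $u_i$ and $v_i$ are generated by
generators from block~$s$ and letters below~$s$, and all these letters together form a reduced set. Thinning again, we
can write
\[u_i=F(b,\vec w_i),\qquad v_i=F'(b,\vec w_i),\]
where $F$, $F'$, $b\in M_0$, and the shape of $\vec w_i$ do not depend on~$i$. By Lemma~\ref{lem:block}(iii), applied in
each coordinate, we may replace the markers of $\vec w_i$ indexed by $L_{s,e}$ with a fixed tuple.

Define the \emph{address} of $z_t$ to be~$t$, that of a thread to be its first node, and that of a marker from block~$t$
to be $t$ followed by the index of the marker. Since the union of the $\vec w_i$ is reduced, two of its threads with the
same address are equal. We can therefore thin out so that corresponding addresses have the same length, and each letter
of~$\vec w_i$ is either constant, or has an address beginning with $\pi\cat\beta_i$, where $\pi$ is constant and
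$\p{\beta_i:i<\kappa}$ is strictly monotone.

Each of these finitely many sequences $\p{\beta_i}$ lies in~$J$, or in an order $L_{t,e'}$ with
$\kappa_{t,e'}\ne\kappa$. As the cofinality of~$\lambda$ is not~$\kappa$ either, the sequence approaches a cut whose far
side begins with a copy of~$\Z$. In particular, no $\kappa$-sequence approaches the cut from that side.

Call an element an \emph{entry} of $\vec w_i$ if it directly follows one of the prefixes $\pi$ in an address or a node
of~$\vec w_i$. After further thinning, each entry is either constant or one of the~$\beta_i$, the order relations among
the entries of $\vec w_i$ do not depend on~$i$, and each sequence of entries stays on one side of each of the cuts.

For each sequence $\p{\beta_i}$, choose $\beta^*$ on the far side of its cut, closer to the cut than all entries of all
$\vec w_i$ on that side. Do so in such a way that the elements $\beta^*$ satisfy the same order relations as the
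corresponding elements~$\beta_0$. Let $\vec w^*$ result from $\vec w_0$ by replacing each prefix $\pi\cat\beta_0$ with
$\pi\cat\beta^*$ in all addresses and branches. When a block is moved in this way, we replace its markers by any markers
of the new block in the same order.

Fix $i$. For all sufficiently large~$j$, each $\beta_j$ has the same position as $\beta^*$ relative to the entries
of~$\vec w_i$. Hence $\vec w_i,\vec w^*$ is a reduced tuple of the same shape as $\vec w_i,\vec w_j$. Since
$u_i<u_j<v_i$, Lemma~\ref{lem:shape}(i) gives $u_i<F(b,\vec w^*)<v_i$.
\end{proof}

It follows that $M_{\prec s}\subseteq K_{s,1}\subseteq K_{s,2}\subseteq M_{\preceq s}$. Together with
Corollary~\ref{cor:support}(ii), this yields
\begin{equation}\label{eq:meet}
M_{\preceq s}=\bigcap_{t\succ s}K_{t,1}.
\end{equation}

\section{Local definability}\label{sec:local}

A function $H$ from a subset of $M^2$ to~$M$ \emph{respects scales} if for all $s$ and~$e$,
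\[\abs{p-p'}\in K_{s,e}\implies\abs{H(p)-H(p')}\in K_{s,e}.\]
By~\eqref{eq:meet}, the same implication then holds for each $M_{\preceq s}$. We do not assume that $H$ is definable in
any way.

\begin{Thm}\label{thm:local}
Let $t_0$ be a node, and let $H\colon(M_{\preceq t_0})^2\to M$ respect scales. There are a node $s$ extending~$t_0$, a
square $Q\subseteq(M_{\preceq t_0})^2$ of side $a_2(s)$, and a function $G$ on~$Q$ coded in~$M$, such that
\[\abs{H(p)-G(p)}\in K_{s,1}\quad\text{for all }p\in Q.\]
\end{Thm}
\begin{proof}
Let $k_0$ be the length of~$t_0$. Assign to each $i\ge k_0$ a pair $\p{k,F}$, where $k_0\le k\le i$ and $F$ is an
integer-valued binary operation, so that every pair is used infinitely often.

We try to construct a chain of nodes $s_i$ of length $i\ge k_0$, starting with $s_{k_0}=t_0$, and points
$y_i\in S_{s_i}$ in~$M$. Write $x_i=\sum_{k_0\le j<i}y_j$. At step~$i$, with assigned pair $\p{k,F}$, say that
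$y\in S_{s_i}$ is \emph{captured} if
\begin{equation}\label{eq:capt}
\abs{H(x_i+y)-H(x_k)-F(x_i-x_k+y,b)}\in K_{s_i,1}\quad\text{for some }b\in M_{\prec s_i}.
\end{equation}
If all points of $S_{s_i}$ in~$M$ are captured, the construction stops.

Otherwise let $y_i$ be a point that is not captured, and put $d_i=H(x_i+y_i)-H(x_i)$. Both $y_i$ and $d_i$ belong to
$M_{\preceq s_i}$. By Lemma~\ref{lem:reduce} and Corollary~\ref{cor:support}(i), they are values of expressions whose
letters are generators from block~$s_i$ or lie below~$s_i$. The letters of the second kind are left of $s_i\cat\alpha$
for all sufficiently large~$\alpha$. Choose such an $\alpha$ for which the label of $s_i\cat\alpha$ is our expression
for~$y_i$, and put $s_{i+1}=s_i\cat\alpha$. Then $y_i=y_{s_{i+1}}$ in~$M$.

\paragraph{The construction stops.}
Suppose not, and put $\eta=\bigcup_is_i$ and $c=c_{\eta,k_0}$. Then $c=x_i+c_{\eta,i}$ for all $i\ge k_0$. By
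Lemma~\ref{lem:reduce}, $H(c)$ and $H(x_{k_0})$ are generated by a finite reduced set $\Sigma$ that contains a thread
$\p{\eta,k'}$ and the generators $z_{\eta\res j}$ for $1\le j<k'$. No other thread of~$\Sigma$ has a node on~$\eta$.
Choose $k\ge k_0,k'$ such that no other letter of $\Sigma$ has a node extending~$s_k$.

We have $H(x_k)=H(x_{k_0})+\sum_{k_0\le j<k}d_j$, and $c_{\eta,k'}$ is the sum of $c_{\eta,k}$ and the points
$y_{\eta\res(j+1)}$ with $k'\le j<k$. Each of these $d_j$ and $y_{\eta\res(j+1)}$ is generated by block $\eta\res j$ and
letters left of~$s_k$. Consequently,
\[H(c)-H(x_k)\in\cl(W,c_{\eta,k},P),\]
where $P$ is a finite set of letters left of~$s_k$, and $W$ consists of the letters of~$\Sigma$ to the right of~$s_k$
and finitely many generators from the blocks $\eta\res j$, $j<k$.

The set $W$ is reduced, and its nodes are $\succ s_k$. Moreover, $H(c)-H(x_k)\in M_{\preceq s_k}$, as $H$ respects
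scales. By Lemma~\ref{lem:shape}(ii), we can drop~$W$: there are an operation $F_0$ and $b_0\in\cl(P)$ such that
\[H(c)-H(x_k)=F_0(c_{\eta,k},b_0).\]
Define $F(p,\p{p',b})=F_0(p+p',b)$. For each $i\ge k$, the pair $b=\p{c_{\eta,i+1},b_0}$ lies in $M_{\prec s_i}$, and
\[H(c)-H(x_k)=F(x_i-x_k+y_i,b).\]
Also $\abs{H(c)-H(x_i+y_i)}\in K_{s_i,1}$, since $c-x_i-y_i=c_{\eta,i+1}$. Thus $y_i$ is captured at any step $i$ to
which $\p{k,F}$ is assigned, a contradiction.

\paragraph{The last step gives $G$.}
Suppose the construction stops at step~$i$, with pair $\p{k,F}$. Write $s=s_i$, $u=x_i-x_k$, and
$h=H(x_i+\min S_s)-H(x_k)$. Let $y\in S_s$, and let $b$ be as in~\eqref{eq:capt}. The diameter of $S_s$ is at most
$a_2(s)\in K_{s,2}$, hence $\abs{F(u+y,b)-h}\in K_{s,2}$. In particular,
\[\abs{F(u+y,b)-h}<a_3(s).\]
Let $b(y)$ be the least element satisfying this inequality in place of~$b$. Then $b(y)\le b$, so $b(y)\in M_{\prec s}$,
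and
\[\delta=\abs{F(u+y,b)-F(u+y,b(y))}<2a_3(s).\]
In each coordinate, $u$ is the sum of a transversal whose nodes are $\succ s$. By (T) and~(D2), almost every coordinate
of~$\delta$ is therefore definable from the corresponding coordinate of~$y$ and elements of $B_{\prec s}$.
Lemma~\ref{lem:block}(ii) gives $\delta<a_1(s)$.

The function $y\mapsto H(x_k)+F(u+y,b(y))$ on $S_s$ is coded in~$M$, and we have shown that it differs from $H(x_i+y)$
by an element of~$K_{s,1}$. Let $Q$ be the square of the net $z_s$, translated by~$x_i$. For $p\in Q$, let $G(p)$ be the
value of this function at the least $y\in S_s$ such that $\abs{p-x_i-y}\le a_1(s)$. This $G$ has the required property
because $H$ respects scales.
\end{proof}

\section{Recovering the arithmetic}\label{sec:recover}

Let $N\vDash\vtc$ have the same order type as~$M$. We may assume that $N$ and $M$ are the same ordered set. By
Lemma~\ref{lem:gap}, each $K_{s,e}$ is closed under addition and multiplication of both models, and
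$\abs{u-v}\in K_{s,e}$ has the same meaning in both.

\begin{Lem}\label{lem:matrix}
In $N$, let $b\ge1000$ be even, and let $R\subseteq[0,b)^2$ be a $\mathrm{TC}^0$ relation with parameters that contains
all pairs with a zero coordinate. There are order isomorphisms $\sigma,\tau$ of $[0,b)$ onto bounded initial segments
of~$M$ such that $(\sigma\times\tau)[R]$ is coded in~$M$.
\end{Lem}
\begin{proof}
All calculations in this proof take place in~$N$. For rationals $x,y$, let $\theta(x)$ be twice the distance from $x$ to
the nearest integer, and put
\[\psi(x,y)=\begin{cases}\min\{\theta(x),\theta(y)\}&\text{if }\p{\fl x\bmod b,\fl y\bmod b}\in R,\\
0&\text{otherwise.}\end{cases}\]
This function has values in $[0,1]$ and is $2$-Lipschitz. Choose nodes $t\prec t_0$ of length~$1$ with
$b\in M_{\preceq t}$, and a logarithmic $n$ with $b^{3n}>M_{\preceq t_0}$. Define
\[H(p)=\Bigl\lfloor\sum_{i\le n}b^i\psi(p/b^{3i})\Bigr\rfloor.\]
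Then $\abs{H(p)-H(p')}\le3\abs{p-p'}+1$, so $H$ respects scales. Take $s$, $Q$, and $G$ from Theorem~\ref{thm:local},
and put $K=K_{s,1}$. We have $b\in K$.

In~$N$, the set $Q$ is a rectangle whose side lengths are not in~$K$. Let $j\le n$ be maximal such that both are at
least $b^{3j+2}$. Then $b^{3j+5}\notin K$, hence $b^j\notin K$. Put $\ell=b^{3j}$. The rectangle $Q$ contains a square
$Q'$ of side $b\ell$ whose corners have coordinates divisible by~$b\ell$. We view $Q'$ as a $b\times b$ array of cells
of side~$\ell$.

On $Q'$, the terms with $i<j$ in the definition of~$H$ add up to at most $b^j/(b-1)$. The sum of the terms with $i>j$
varies by at most $\sum_{i>j}2b^{-2i}b\ell\le3b^{j-1}$. Every element of $K$ is smaller than $b^j/1000$. Hence there is
a constant $h$ such that
\[\abs{G(p)-h-b^j\psi(p/\ell)}<b^j/100\quad\text{for all }p\in Q'.\]
Call $p\in Q'$ \emph{high} if $G(p)>h+\frac34b^j$, and \emph{low} if $G(p)<h+\frac14b^j$. Both sets are coded in~$M$,
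since they are defined by comparing $G(p)$ with fixed elements of the order. We have $\psi(p/\ell)>0.7$ at high points
and $\psi(p/\ell)<0.3$ at low points. Conversely, $p$ is high if $\psi(p/\ell)=1$, and low if $\psi(p/\ell)=0$.

Consider the horizontal line through the centres of the bottom row of cells. On this line,
$\psi(p/\ell)=\theta(p_1/\ell)$. The centre of each cell is high, the boundaries of cells are low, and there is no low
point between two high points of the same cell. Thus the set consisting of the first high point in each cell is coded
in~$M$. Its increasing enumeration in~$M$ gives an order isomorphism $\sigma$ from the set $[0,b)$ of columns onto an
initial segment of~$M$. It also gives an $M$-coded choice of one coordinate $u$ in each column with
$\theta(u/\ell)>0.7$. Define $\tau$, and one coordinate $v$ in each row, in the same way. A cell belongs to $R$ iff its
chosen point $\p{u,v}$ is not low. This codes $(\sigma\times\tau)[R]$ in~$M$.
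\end{proof}

\begin{Lem}\label{lem:iso}
For each node $t$, the ordered semiring induced by $N$ on $K_{t,1}$ is isomorphic to the one induced by~$M$.
\end{Lem}
\begin{proof}
Fix $a>K_{t,1}$, and in~$N$, let $b>4a^2$ be even. Let $R$ have full row~$0$ and full column~$0$. For $u,v<a$, let its
row $1+au+v$ contain in addition the four columns
\[1+u,\qquad1+a^2+v,\qquad1+2a^2+(u+v),\qquad1+3a^2+uv,\]
all computed in~$N$. Apply Lemma~\ref{lem:matrix}. Restrict $\sigma$ to the four consecutive ranges of $a^2$ columns,
and translate the domains (in~$N$) and images (in~$M$) to start at~$0$. We obtain order isomorphisms
$\sigma_0,\dots,\sigma_3$ from $[0,a^2)$ onto initial segments of~$M$ such that the functions
\[A(\sigma_0u,\sigma_1v)=\sigma_2(u+^Nv),\qquad P(\sigma_0u,\sigma_1v)=\sigma_3(u\cdot^Nv)\qquad(u,v<a)\]
are coded in~$M$.

Order isomorphisms preserve $0$ and successor. Hence $A(0,0)=0$, and $A$ increases by~$1$ when either argument does. By
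induction in~$M$, $A(i,k)=i+k$. It follows that $\sigma_0,\sigma_1,\sigma_2$ agree below~$a$, and that $\sigma_0$
preserves sums that are below~$a$.

Similarly $P(i,1)=i$, so $\sigma_3$ also agrees with $\sigma_0$ below~$a$. Therefore $P(i,0)=0$, and
$P(i,k+1)=P(i,k)+i$ whenever $P(i,k+1)<\sigma_3(a)$. By induction in~$M$, $\sigma_0$ preserves products that are
below~$a$. Finally, $[0,u]$ is order isomorphic to $[0,\sigma_0u]$, so $\sigma_0$ maps $K_{t,1}$ onto itself.
\end{proof}

To combine these isomorphisms, we need a rigidity property of~$M$.

\begin{Lem}\label{lem:rigid}
Let $t\prec t_0\prec t'$ be nodes of length~$1$. Every automorphism $\rho$ of the ordered semiring
$K_{t',1}\subseteq M$ fixes $M_{\preceq t}$ pointwise.
\end{Lem}
\begin{proof}
The function $H(u,v)=\rho(u)$ respects scales by Lemma~\ref{lem:gap}. Take $s$, $Q$, and $G$ from
Theorem~\ref{thm:local}. Put $K=K_{s,1}\supseteq M_{\preceq t}$, and write $u\approx v$ for $\abs{u-v}\in K$. Let $p$ be
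the lower left corner of~$Q$, and put $\Phi(u)=G(p+\p{u,0})-G(p)$ for $u\le a_2(s)$. Then $\Phi$ is coded in~$M$, and
$\Phi(u)\approx\rho(u)$ by additivity of~$\rho$.

Let $w=\fl{\sqrt{a_2(s)}}$, which is not in~$K$, and let $c\in K$. For all $i<c$, we have
$\Phi((i+1)w)\approx\Phi(iw)+\Phi(w)$. The errors form a coded sequence, so their maximum lies in~$K$. Summing, we get
$\Phi(cw)\approx c\Phi(w)$. Hence $\rho(c)\rho(w)\approx c\rho(w)$. As $\rho(w)\notin K$, this implies $\rho(c)=c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each node $t$ of length~$1$, let $\sigma_t$ be an isomorphism given by Lemma~\ref{lem:iso}. It preserves each
$K_{s,1}\subseteq K_{t,1}$, because these sets are defined from the order. If $t\prec t_0\prec t'\prec t''$ have
length~$1$, then $\sigma_{t''}\circ\sigma_{t'}^{-1}$ is an automorphism of $K_{t',1}\subseteq M$. By
Lemma~\ref{lem:rigid}, $\sigma_{t'}$ and $\sigma_{t''}$ agree on~$K_{t,1}$. The sets $K_{t,1}$ cover~$M$, so the maps
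$\sigma_t$ converge pointwise to an isomorphism from $N$ onto~$M$.
\end{proof}

\begin{Cor}\label{cor:friedman}
Every completion of $\PA$ has a nonstandard model whose order type is not the order type of a model of any other
completion.\qed
\end{Cor}

Recall that an \emph{integer part} of an ordered field is a discretely ordered subring $Z$ such that every element of
the field lies in $[n,n+1)$ for some $n\in Z$. In an exponential field, it is an \emph{exponential integer part} if its
positive elements are closed under~$\exp$. A countable real-closed field with a nonstandard integer part satisfying
$\PA$ is recursively saturated~\cite{dks}. It is therefore resplendent, and it has integer parts satisfying different
completions of~$\PA$. This fails for uncountable fields:

\begin{Cor}\label{cor:ip}
Every completion of $\PA$ has a nonstandard model $M$ whose ring of integers is an exponential integer part of a
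real-closed exponential field~$R$, and is up to isomorphism the only integer part of~$R$ that satisfies~$\vtc$.
\end{Cor}
\begin{proof}
Take $M$ from Theorem~\ref{thm:main}, with ring of integers~$Z$. The field $R$ is provided by
\cite[Corollary~3.2]{jer}. If $Z'$ is another integer part of~$R$, rounding down to~$Z'$ is an order isomorphism
$Z\to Z'$ that fixes~$0$. Now apply Theorem~\ref{thm:main}.
\end{proof}

Finally, the order alone can prevent a model of $\vtc$ from being an exponential integer part. This answers the first
part of \cite[Question~7.1]{jer}, and it does not require Theorem~\ref{thm:main}.

\begin{Prop}\label{prop:eip}
There is a model of $\mathsf{I\Delta_0+\Omega_1}$, hence of $\vtc$, that is not an exponential integer part of any
ordered exponential field.
\end{Prop}
\begin{proof}
Paris and Mills~\cite{pm} proved that if $I$ is a proper cut closed under multiplication in a countable model of~$\PA$,
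then some elementary extension has $I$ as its set of elements with countably many predecessors. Apply this to
$I=\bigcup_{n\in\omega}[0,a^n]$ for a nonstandard~$a$. In the extension, let $C=\bigcup_{i\in I}[0,2^i]$. Then
$C\vDash\mathsf{I\Delta_0+\Omega_1}$, and $C$ is uncountable since $2^a>I$.

Suppose that the ring of integers of~$C$ is an exponential integer part. Then $\exp(1)\ge2$, so
$\exp(n+1)\ge2\exp(n)$. Sending each positive $n\in C$ to the binary length of $\exp(n)$ is thus an injection into the
countable set~$I$, which is impossible.
\end{proof}

\section{Conclusion and open problems}\label{sec:concl}

The order type of a countable nonstandard model says nothing about its arithmetic, whereas that of an uncountable model
can determine the model completely. Our examples are large, since we use a separate cardinal for every family of
markers.
\begin{Que}
Does ZFC prove that some model of $\PA$ of cardinality $\aleph_1$, or $2^{\aleph_0}$, is determined by its order type?
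\end{Que}

The proof of Theorem~\ref{thm:main} needs little from~$N$: division with remainder, and the sum defining the
function~$H$ in Lemma~\ref{lem:matrix}.
\begin{Que}
Does Theorem~\ref{thm:main} hold with $\mathsf{IE_1}$ in place of $\vtc$?
\end{Que}

If a model of $\vtc$ is an exponential integer part of a field with $\exp(1)=2$, then
$n\mapsto\fl{\log_2\exp(n)}$ is an order isomorphism of the model onto its logarithmic cut. This suggests a possible
answer to the remaining part of \cite[Question~7.1]{jer}.
\begin{Que}
Is every model of $\vtc$ that is order isomorphic to its logarithmic cut an exponential integer part of a real-closed
exponential field?
\end{Que}

\end{document}
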